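\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ch}{{\mathcal H}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\tO}{\widetilde O}
\newcommand{\e}{\epsilon}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aut}{aut}

\begin{document}

\title{The Final Size of the $H$-Free Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Fix a strictly 2-balanced graph $H$ with $r$ edges. Grow a graph on $n$ vertices by
repeatedly adding a uniformly random pair that does not complete a copy of $H$, until no
such pair remains. Let $D$ be the number of copies of $H$ in $K_n$ through a given pair,
and define $p_*$ by $\int_0^{p_*}\exp(Ds^{r-1})\,ds=1$. We prove that asymptotically
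almost surely every vertex of the final graph has degree $(1\pm n^{-c})p_*n$, where
$c=c(H)>0$. This determines the asymptotic number of edges, which was known only for
$H=K_3$. For $K_3$ it replaces the known relative error $o(1)$ by a power of $n$, and
shows that the triangle-free process ends with
$\frac{1}{2\sqrt2}\,n^{3/2}\sqrt{\log n+\log\log n+\log 2+o(1)}$ edges. The results follow
from a general theorem on random greedy independent sets, which also covers hypergraph
processes.
\end{abstract}

\section{Introduction}

Let $H$ be a fixed graph. The {\bf $H$-free process} starts from $n$ isolated vertices. At
each step it adds one edge, chosen uniformly among the non-edges whose addition creates no
copy of $H$. It stops at a maximal $H$-free graph, and we write $M$ for the number of edges
of this graph. The natural class of graphs to consider is the following. A graph $H$ with
$v_H$ vertices and $r\ge3$ edges is {\bf strictly 2-balanced} if
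$(e_{H'}-1)/(v_{H'}-2)<(r-1)/(v_H-2)$ for every proper subgraph $H'$ with at least three
vertices. Cliques and cycles are examples.

The first bounds on $M$ are due to Erd\H{o}s, Suen and Winkler \cite{esw}, Bollob\'as and
Riordan \cite{br}, and Osthus and Taraz \cite{ot}. Bohman \cite{b} proved that
$M=\Theta(n^{3/2}\sqrt{\log n})$ asymptotically almost surely (a.a.s.) when $H=K_3$. Bohman
and Keevash \cite{bk1} extended the lower bound to all strictly 2-balanced graphs, and
conjectured a matching upper bound on the maximum degree. That conjecture was proved for
$K_4$ by Warnke \cite{w4} and Wolfovitz \cite{wo}, for cycles by Picollelli \cite{p} and
Warnke \cite{wc}, and in general in a recent preprint of He \cite{he}. These results
determine $M$ up to a constant factor. To our knowledge the constant has been found in just
one case: Fiz Pontiveros, Griffiths and Morris \cite{fgm} and Bohman and Keevash \cite{bk2}
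showed that $M=(\frac1{2\sqrt2}+o(1))n^{3/2}\sqrt{\log n}$ for $H=K_3$.

We determine $M$, and every degree, up to a factor $1\pm n^{-c}$ for every strictly
2-balanced graph. Given $r$ and $D$, define $p_*=p_*(r,D)$ by
\begin{equation}\label{eq:pstar}
\int_0^{p_*}e^{Ds^{r-1}}\,ds=1,\qquad\text{so that}\qquad
p_*\sim\left(\frac{\log D}{(r-1)D}\right)^{1/(r-1)}\quad\text{as }D\to\infty .
\end{equation}
Our main result (Theorem~\ref{thm:main} below) has three consequences.

\begin{theorem}\label{thm:graph}
Let $H$ be strictly 2-balanced with $r$ edges, and let $D$ be the number of copies of $H$
in $K_n$ that contain a given pair. There is $c>0$ such that a.a.s.\ every vertex of the
final graph of the $H$-free process has degree $(1\pm n^{-c})p_*n$. In particular, a.a.s.
\[
M=\left(\frac12+o(1)\right)\left(\frac{(v_H-2)\aut(H)}{2r(r-1)}\right)^{\frac1{r-1}}
n^{2-\frac{v_H-2}{r-1}}(\log n)^{\frac1{r-1}} .
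\]
\end{theorem}
\noindent
For example, $M\sim n^{8/5}(\frac1{40}\log n)^{1/5}$ for $K_4$ and
$M\sim n^{4/3}(\frac1{12}\log n)^{1/3}$ for $C_4$. The estimate is new for the triangle as
well, where it gives every logarithmic correction to the result of \cite{fgm,bk2}.

\begin{theorem}\label{thm:triangle}
Define $s=s(n)$ by $\int_0^se^{u^2}du=\sqrt n$. There is $c>0$ such that in the
triangle-free process a.a.s.\ $M=(1\pm n^{-c})\,s\,n^{3/2}/2$. In particular, a.a.s.
\[ M=\frac{n^{3/2}}{2\sqrt2}\sqrt{\log n+\log\log n+\log2+o(1)} . \]
\end{theorem}
\noindent
The process and the notion of a strictly $k$-balanced $k$-uniform hypergraph are defined as
above, with $k$ in place of 2 and with subgraphs on more than $k$ vertices.

\begin{theorem}\label{thm:hyper}
Let $H$ be a strictly $k$-balanced $k$-uniform hypergraph with $r\ge3$ edges and minimum
degree at least two. Let $D$ be the number of copies of $H$ on $[n]$ that contain a given
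$k$-set as an edge. There is $c>0$ such that a.a.s.\ every vertex has degree
$(1\pm n^{-c})p_*\binom{n-1}{k-1}$ at the end of the $H$-free process.
\end{theorem}
\noindent
We do not optimize $c$. We also do not bound the independence number of the final graph, so
there is no new Ramsey bound here. The lower bounds on $R(3,t)$ and $R(4,t)$ in \cite{b}
have since been surpassed by other constructions; see, for example, \cite{hhkp,mv}.

We work in the setting of Bennett and Bohman \cite{bb}. Let $\ch$ be an $r$-uniform
$D$-regular hypergraph on a set $V$ of $N$ vertices. The {\bf random greedy algorithm}
examines the vertices in a uniformly random order, and accepts a vertex unless it forms an
edge with vertices already accepted. The $H$-free process is the case in which
$V=\binom{[n]}2$ and the edges are the copies of $H$. Let $\Delta_j$ be the largest number
of edges through $j$ given vertices. Let $\Gamma$ be the maximum, over $v\ne v'$, of the
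number of $(r-1)$-sets that form an edge both with $v$ and with $v'$. Let $T$ be the
symmetric stochastic matrix with zero diagonal in which $T(u,v)$ is the number of edges
through $u$ and $v$, divided by $(r-1)D$. Set $\kappa=D^{1/(r-1)}$.

The following heuristic explains both (\ref{eq:pstar}) and our hypotheses. Examine each
vertex at a uniformly random time $t\in[0,1]$, and let $p(t)$ be the density of accepted
vertices. If these vertices resemble a binomial random set, then a vertex is still
available with probability about $\exp(-Dp^{r-1})$. Hence $p'=\exp(-Dp^{r-1})$, which gives
$p(1)=p_*$. Now suppose that the density at $u$ is perturbed to $p+y_u$. To first order,
$y'$ is a negative multiple of $Ty$, and the multiplier has integral of order $\log D$. A
negative eigenvalue of $T$ could therefore magnify an error by a power of $D$. Our second
hypothesis rules this out; the first is that of \cite{bb}. We write $\|\cdot\|_p$ for the
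$\ell^p$ norm on ${\mathbb R}^V$ and for the corresponding operator norm.

\begin{theorem}\label{thm:main}
For $r\ge3$ and $0<\e<1$ there is $c>0$ such that the following holds. Suppose that
\begin{itemize}
\item[(H1)] $N\le D^{1/\e}$, \ $\Gamma\le D^{1-\e}$, \ and $\Delta_j\le\kappa^{r-j}D^{-\e}$
for $2\le j\le r-1$;
\item[(H2)] there is a symmetric stochastic matrix $F$, with entries at most
$\kappa^{-1}D^{-\e}$, such that $\|T-F\|_2\le D^{-\e}$ and $\|e^{-sF}\|_\infty\le1/\e$ for
all $s\ge0$.
\end{itemize}
Fix $W\subseteq V$ with $|W|\ge\kappa D^{\e}$. Then the algorithm accepts
$(1\pm D^{-c})p_*|W|$ vertices of $W$, except with a probability that decays faster than
every power of $D$.
\end{theorem}
\noindent
The choice $W=V$ is allowed, because the rows of $F$ sum to 1. Bennett and Bohman proved the
lower bound $\Omega(p_*N)$ under (H1) alone. Nie and Verstra\"ete \cite{nv} analyzed the
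algorithm on hypergraphs of large girth.

The proof has two phases. In the first we follow the algorithm until an available vertex
conflicts with only about $D^\alpha$ others, where $\alpha>0$ is small. The errors in the
numbers of conflicts satisfy a linear integral equation whose kernel is the current conflict
graph. For the triangle, \cite{fgm,bk2} control this feedback by tracking a large family of
subgraph counts. We instead track the conflict graph as a matrix, and show by a trace
supermartingale that it stays close to $F$ in operator norm. This is the main new step.

In the second phase we compare the rest of the algorithm with the same algorithm on a tree.
This plan is used by Keevash \cite{k} and in a preprint of OpenAI \cite{oai} to find the
sharp constant for the triangle removal process. In particular, the backwards search, its
coupling with a tree, and the passage from $\ell^2$ to $\ell^p$ stability by interpolation
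all appear in \cite{k} for greedy matchings. Searches in order of priority go back to
\cite{no,yyi}. Here the method must handle constraints of several sizes, and give estimates
strong enough for a union bound over vertices.

Section~\ref{sec:prelim} collects notation and tools. The two phases occupy
Sections~\ref{sec:traj} and~\ref{sec:final}. We deduce
Theorems~\ref{thm:graph}--\ref{thm:hyper} in Section~\ref{sec:H}, and prove two matrix
inequalities in Section~\ref{sec:matrix}.

\section{Preliminaries}\label{sec:prelim}

Except in Section~\ref{sec:H}, we fix $\ch$, $F$ and $W$ as in Theorem~\ref{thm:main} and
take $D$ large. Let $\alpha>0$ be sufficiently small in terms of $r$ and $\e$, and set
\[ \ell=\log D,\qquad \theta=D^{-\alpha},\qquad \delta=\theta^{1/3},\qquad p=50/(\alpha\e). \]
Thus $N^{1/p}\le\theta^{-1/50}$. The letter $C$ denotes a constant that depends only on $r$
and $\e$, and not on $\alpha$; it may change from line to line. The notation $\tO$ hides a
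fixed power of $\ell$. An event holds {\bf with very high probability} (w.v.h.p.) if its
failure probability decays faster than every power of $D$.

We use the Schur test $\|A\|_2^2\le\|A\|_1\|A\|_\infty$, the bound $\|A\|_p\le\|A\|_\infty$
for symmetric $A$, and the Riesz--Thorin inequality
$\|A\|_p\le\|A\|_2^{2/p}\|A\|_\infty^{1-2/p}$. By (H2), $\|e^{-sF}\|_2$ is bounded for
$s\ge0$, so $F$ is positive semidefinite.

We run the algorithm in a continuous time $x$. Put
\[ \Lambda(x)=x^{r-1},\qquad \lambda(x)=\Lambda'(x),\qquad a(x)=e^{\Lambda(x)}/\kappa,\qquad
t(x)=\int_0^xa(s)\,ds, \]
and define $x_0,x_1$ by $t(x_0)=\theta$ and $t(x_1)=1+\theta$. We have
$t(x)\sim a(x)/\lambda(x)$ as $x\to\infty$, and $t(\kappa p_*)=1$. Therefore
\begin{equation}\label{eq:times}
\Lambda(x_0)\sim\Big(\frac1{r-1}-\alpha\Big)\ell,\quad \Lambda(x_1)\sim\frac{\ell}{r-1},\quad
x_1=\kappa p_*+O(\theta),\quad a(x_0)\sim\theta\lambda(x_0).
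\end{equation}
In particular, $a(x)=\tO(\theta)$ for $x\le x_0$.

Let $I$ be the current set of accepted vertices. A vertex $u\notin I$ is {\bf open} if
$I\cup\{u\}$ contains no edge, and $O$ is the set of open vertices. During $[0,x_0]$ each
open vertex is accepted at rate $a(x)$. At time $x_0$ the open vertices receive independent
uniform {\bf priorities} in $[\theta,1+\theta]$, and are examined in increasing order. Each
new vertex of $I$ is uniform among the open vertices, so the final set has the right
distribution.

The hypothesis (H1) enters through the following count.

\begin{lemma}\label{lem:count}
Let $v\in U\subseteq V$ with $|U|=\tO(1)$, and give each edge $h$ the weight
$\kappa^{-|h\sm U|}$.
\begin{itemize}
\item[(a)] The edges with $2\le|h\cap U|\le r-1$ have total weight $\tO(D^{-\e})$, and the
edges through $v$ have total weight $\tO(1)$.
\item[(b)] There are $\tO(D^{1-\e})$ pairs of distinct edges $h,h'$ with $h\cap U=\{v\}$,
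$h'\subseteq U\cup h$ and $h'\not\subseteq U$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), sum over the $\tO(1)$ choices of $h\cap U$. For (b), let $j=|h'\sm U|$. If
$j\le r-2$, choose $h'\cap U$, then $h'$, and then $h\supseteq\{v\}\cup(h'\sm U)$. This
gives $\tO(\Delta_{r-j}\Delta_{j+1})=\tO(D^{1-2\e})$ pairs. If $j=r-1$, then $h'$ arises
from $h$ by exchanging $v$ for another vertex of $U$, which gives $\tO(\Gamma)$ pairs.
\end{proof}

We need Freedman's inequality in continuous time \cite[Lemma 2.1]{vdg}. It states that a
martingale which starts at 0, has jumps of size at most $b$, and has predictable quadratic
variation at most $\sigma^2$, ever reaches $y>0$ with probability at most
$\exp(-y^2/(2by+2\sigma^2))$. Hence its absolute value is $\tO(b+\sigma)$ at all times
w.v.h.p. The next two lemmas are deterministic, and are proved in Section~\ref{sec:matrix}.

\begin{lemma}\label{lem:trace}
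Fix an integer $m\ge1$. Let $R,Y$ be symmetric matrices and $Q$ an orthogonal projection.
Suppose that $QY=0$, $\|R\|_2=\tO(1)$ and $\|RQ\|_2,\|Y\|_2\le\delta$. Then
\begin{multline*}
\tr\big((1-Q)R(1-Q)+Y\big)^{2m}=\tr R^{2m}-2m\tr(QR^{2m})+2m\tr(YR^{2m-1})\\
+\tO(\delta^{1/2})\tr\big[(R^{2m}+\delta^m)(Q+\delta^{-2}Y^2)\big].
\end{multline*}
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $[x',x'']\subseteq[0,x_1]$, and let $J_s$ be a decreasing family of coordinate
projections on this interval. Let $S_s$ be a positive multiple of $J_s$. Suppose that for
$s<x''$ the matrices $A_s$ and $S_s$ satisfy $\|A_s\|_\infty=\tO(1)$,
$\|FS_s\|_\infty\le20$ and
\[ \|A_s-\lambda(s)J_sFS_s\|_2,\ \ \|F^{1/2}(S_s-1)F^{1/2}\|_2\ =\ \tO(\delta^{1/4}). \]
If $y$ and $z$ are bounded and $z(x)=y(x)-J_x\int_{x'}^xA_sz(s)\,ds$ on $[x',x'']$, then
\[ \|z(x)\|_p\le\|y(x)\|_p+C\int_{x'}^x\lambda(s)\|y(s)\|_p\,ds+o(1)\sup_{s\le x}\|z(s)\|_p . \]
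\end{lemma}
\noindent
All functions of time to which we apply this lemma are piecewise continuous.

\section{Trajectory}\label{sec:traj}

In this section $x\le x_0$, and we usually suppress $x$ from the notation. Let $J$ be the
coordinate projection onto $O$, and let $S=\kappa aJ$. For a vertex $u$ and a real parameter
$X$, put
\[ a_u=a\,{\bf 1}[u\in O],\qquad b_u={\bf 1}[u\in I]+a_u,\qquad
w_u^X={\bf 1}[u\in I]+(X-x)a_u . \]
Write $b(U)=\prod_{u\in U}b_u$. Note that $b_u\le1$, and that $|w_u^X|=\tO(b_u)$ when
$X=\tO(1)$. One may think of $w^X_u$ as the predicted probability that $u$ is in $I$ at time
$X$. For distinct open vertices $v,f$ define
\[ A^X(v,f)=a\sum_{h\ni v,f}\ \prod_{u\in h\sm\{v,f\}}w_u^X , \]
and let all other entries of $A^X$ be zero. We call the vertices of $h\sm\{v,f\}$ the
{\bf inner} vertices of the corresponding term. The matrix $A^X$ is symmetric, and is a
polynomial in $X$ of degree at most $r-2$. At time 0 it equals $\lambda(X)T$. Let $Z_v^X$ be
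the sum of row $v$. Our basic error is
\[ z_v=Z_v^x-\lambda(x)\quad\text{for }v\in O,\qquad z_v=0\quad\text{otherwise}. \]
A subscript on a matrix indicates the time.

\begin{theorem}\label{thm:traj}
W.v.h.p., for all $x\le x_0$ and $0\le X\le x_1$, the bounds (C1)--(C5) below hold, and
\begin{gather}
Z_v^X=\lambda(X)+\tO(\delta)\quad\text{for all }v\in O,\label{eq:rows}\\
\|A^X-\lambda(X)JFS\|_2,\ \ \|F^{1/2}(S-1)F^{1/2}\|_2\ =\ \tO(\delta^{1/4}),\label{eq:spec}\\
|W\cap I|=(x+\tO(\delta))|W|/\kappa,\qquad a|W\cap O|=(1+\tO(\delta))|W|/\kappa.\label{eq:W}
\end{gather}
\end{theorem}

\subsection{Crude bounds}

We require the following bounds for all vertices $v,v'$.
\begin{itemize}
\item[(C1)] $\sum_{h\ni v,v'}b(h\sm\{v,v'\})=\tO(1)$, where $v=v'$ is allowed.
\item[(C2)] $\sum_{h\ni v,v'}\sum_{f\in h\sm\{v,v'\}}a_f\,b(h\sm\{v,v',f\})=\tO(\theta)$,
where $v\ne v'$.
\item[(C3)] $\sum a_f\,b((h\cup h')\sm\{v,v',f\})=\tO(\theta)$, where $v=v'$ is allowed. The
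sum is over distinct edges $h,h'$ and vertices $f\in(h\cap h')\sm\{v,v'\}$ such that
$v\in h$ and $|h'\cap(h\cup\{v'\})|\ge2$.
\item[(C4)] $\sum_fF(v,f)\kappa a_f<20$; that is, $\|FS\|_\infty<20$.
\item[(C5)] $\sum_{u\in W}b_u=\tO(|W|/\kappa)$.
\end{itemize}
Fix the implicit factors here to be $\ell^C$, with $C$ large. Let $\tau$ be the first time
at which one of these sums reaches its bound or $\|z\|_\infty\ge\delta$. If there is no such
time, let $\tau=x_0$. All processes in this section are stopped at $\tau$.

For open $g$, let $\cc_g$ be the set of vertices that cease to be open if $g$ is accepted.
It consists of $g$ and the open $u\neq g$ for which some edge $h\ni g,u$ has
$h\sm\{g,u\}\subseteq I$. We say that $g$ {\bf hits} the vertices of $\cc_g$. This relation
is symmetric, so $u$ is hit at rate $a|\cc_u|$. Before $\tau$, for distinct open $u,u'$,
\begin{equation}\label{eq:rates}
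a|\cc_u|=\lambda(x)+z_u+\tO(\theta),\qquad a|\cc_u\cap\cc_{u'}|=\tO(\theta).
\end{equation}
Indeed, $Z_u^x/a$ counts the vertices of $\cc_u\sm\{u\}$ with multiplicity, and (C3) with
$v=v'=u$ bounds the excess. The second estimate is (C3) with $v=u$ and $v'=u'$.

The next claim bounds joint probabilities; compare \cite[Lemma 2.4]{he}. In it and
afterwards, $w_u$ without a superscript means $w_u^{2x_1}$. Thus $b_u\le w_u$ and
$a_u\le w_u/x_1$.

\begin{claim}\label{cl:product}
If $|U|\le\ell^4$, then $e^{-|U|x/x_1}\prod_{u\in U}w_u$ is a nonnegative supermartingale
with initial value $(2x_1/\kappa)^{|U|}$.
\end{claim}
\begin{proof}
Let $P$ be the product. We may assume that $P>0$. Put $U'=U\cap O$. Between acceptances $P$
has derivative $P|U'|(\lambda-1/(2x_1-x))$. An acceptance that hits $U'$ replaces $P$ by 0,
unless the accepted vertex is in $U'$, in which case the new value is at most
$P/((2x_1-x)a)$. By (\ref{eq:rates}) and inclusion--exclusion, the drift of $P$ is at most
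\[ P\Big(|U'|\lambda-a\Big|\bigcup_{u\in U'}\cc_u\Big|\Big)
\le P\big(|U|\tO(\delta)+|U|^2\tO(\theta)\big)\le P|U|/x_1 . \qedhere \]
\end{proof}

\begin{claim}\label{cl:crude}
W.v.h.p.\ no sum in (C1)--(C5) reaches its bound at a time $x\le\tau$.
\end{claim}
\begin{proof}
Let $\Sigma$ be one of the sums, and let $L=\lfloor\ell^2\rfloor$. For $U\subseteq V$,
obtain $\Sigma(U)$ from $\Sigma$ by replacing $(b_u,a_u)$ with $(1,a(x_0))$ for $u\in U$,
and with $(6x_1/\kappa,6/\kappa)$ for $u\notin U$. Let $\Sigma^*$ be the maximum of
$\Sigma(U)$ over $|U|\le2rL$. Expand $\Sigma^L$. In each term, bound the first factor
belonging to a vertex $u$ by $w_u$ or $w_u/x_1$, and its later factors by $1$ or $a(x_0)$.
Since $2e<6$, Claim~\ref{cl:product} shows that $\Sigma^L$ is dominated by a nonnegative
supermartingale with initial value at most $(\Sigma^*)^L$. The maximal inequality gives
$\sup_x\Sigma\le e\Sigma^*$ with probability at least $1-e^{-L}$.

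It remains to bound $\Sigma(U)$. We get $6+o(1)$ for (C4) and $\tO(|W|/\kappa)$ for (C5). In
the other three cases we may assume $v,v'\in U$. Lemma~\ref{lem:count}(a) gives $\tO(1)$ for
(C1). In (C2) and (C3), the terms with $f\in U$ contribute $\tO(a(x_0))=\tO(\theta)$. Here,
for (C3), we apply the lemma first to $h$ with the set $U$, and then to $h'$ with the set
$U\cup h$. The terms with $f\notin U$ and $|h\cap U|\ge2$ contribute $\tO(D^{-\e})$. This
leaves the terms of (C3) with $h\cap U=\{v\}$. In these, $h'$ meets $U\cup h$ at least
twice. They contribute $\tO(D^{-\e})$, by part (a) if $h'\not\subseteq U\cup h$ and by part
(b) otherwise.
\end{proof}

\subsection{Closing rates}

Fix $X\in\{0,\dots,r-2\}$. Let $Q_g$ be the coordinate projection onto $\cc_g$. Accepting
$g$ deletes some rows and columns of $A^X$, and also changes the weights of inner vertices.
Define $Y_g$ by writing the new matrix as $(1-Q_g)A^X(1-Q_g)+Y_g$. Then $Y_g$ is symmetric
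and $Q_gY_g=0$. A dot denotes the derivative in $x$ between acceptances, and sums over $g$
run over $O$.

\begin{claim}\label{cl:step}
The following hold before $\tau$, for distinct open $v,g$.
\begin{itemize}
\item[(i)] $\sum_{f\in\cc_g}|A^X(v,f)|=\tO(\theta)$ and $\|Y_g\|_\infty=\tO(\theta)$.
\item[(ii)] $\|A^X\|_\infty$, $\|\partial_XA^X\|_\infty$ and $a\sum_g\sum_f|Y_g(v,f)|$ are
$\tO(1)$.
\item[(iii)] $\dot A^X+a\sum_gY_g=\lambda(x)A^X-(X-x)B+E$, where
$\|E\|_\infty=\tO(\theta)$, $\|B\|_\infty=\tO(\delta)$, and the vector of row sums of $B$ is
$(\partial_XA^X)z$.
\end{itemize}
\end{claim}
\begin{proof}
(i) The entry $A^X(v,g)$ is $\tO(\theta)$ by (C1). The terms of row $v$ in which $g$ is
inner change by $\tO(\theta)$ in total, by (C2). Every other relevant term comes from an
edge $h\ni v$ that contains some $u\in\cc_g\sm\{g,v\}$. Then there is an edge $h'\ni g,u$
whose other vertices are in $I$, and $h'\ne h$ because $v$ is open. Apply (C3) with $v'=g$
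and with $u$ in the role of $f$.

(ii) The first two bounds follow from (C1). Consider the term of $A^X(v,f)$ given by $h$. If
$g$ is accepted, its contribution to $Y_g$ is $\tO(a\,b(h\sm\{v,f,g\}))$. Each inner open
vertex $g$ is accepted at rate $a=b_g$, and is hit at rate $\tO(1)$. So the third bound also
follows from (C1).

(iii) The common factor $a$ has derivative $\lambda a$, which gives $\lambda A^X$. The drift
of a single weight is
\begin{equation}\label{eq:wdrift}
\big(\lambda(X-x)-1\big)a_u+\big(1-(X-x)a|\cc_u|\big)a_u=-(X-x)\big(z_u+\tO(\theta)\big)a_u .
\end{equation}
Adding these drifts over the inner vertices gives $-(X-x)B$, up to a matrix with row sums
$\tO(\theta)$ in absolute value. Here, for distinct open $v,f$,
\[ B(v,f)=a\sum_{h\ni v,f}\ \sum_{u\in h\sm\{v,f\}}z_ua_u\prod_{u'\in h\sm\{v,f,u\}}w^X_{u'} . \]
This matrix has the stated properties.

Adding the drifts in this way miscounts only the acceptances $g$ that hit two or more
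vertices of $h$. Each causes an error $\tO(a\,b(h\sm\{v,f,g\}))$. Those for which $g$ is not
inner occur at rate $\tO(\theta)$ by (\ref{eq:rates}), so they contribute $\tO(\theta)$ to
row $v$ by (C1). Suppose that $g$ is inner and hits another vertex $u$ of $h$. Then some
edge $h'\ni g,u$ has its other vertices in $I$, and $h'\ne h$ because $h$ has three open
vertices. These cases contribute $\tO(\theta)$ by (C3), with $v'=v$ and with $g$ in the role
of $f$.
\end{proof}

Now follow $Z_v^X$, freezing it just before the acceptance that hits $v$. The entry in
column $f$ is deleted at rate $a|\cc_f\sm\cc_v|=\lambda+z_f+\tO(\theta)$. By
Claim~\ref{cl:step}(iii), the drift of $Z_v^X$ is
\[ -\big[(A^X+(X-x)\partial_XA^X)z\big]_v+\tO(\theta). \]
Its jumps are $\tO(\theta)$ by (i). By (ii), the sum of jump sizes weighted by their rates
is $\tO(1)$, so its predictable quadratic variation is $\tO(\theta)$. Freedman's inequality
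shows that w.v.h.p., for all $x\le\tau$ and all $v$ open at time $x$,
\begin{equation}\label{eq:Z}
Z_v^X(x)=\lambda(X)-\int_0^x\big[(A_s^X+(X-s)\partial_XA_s^X)z(s)\big]_v\,ds+\tO(\theta^{1/2}).
\end{equation}
The error term is a polynomial in $X$ of degree at most $r-2$, and we have bounded it at
$r-1$ points. By Lagrange interpolation, (\ref{eq:Z}) holds for all $0\le X\le x_1$. As
$\|z\|_\infty<\delta$ before $\tau$, we obtain (\ref{eq:rows}) up to time $\tau$. It follows
that every coefficient of $Z_v^X-\lambda(X)$ is $\tO(\delta)$.

We treat $\sum_{u\in W}w_u^X$, for $X\in\{0,1\}$, in the same way. It starts at
$X|W|/\kappa$, and has drift $\tO(\delta|W|/\kappa)$ by (\ref{eq:wdrift}) and (C5). Its
jumps are $\tO(1)$, and its predictable quadratic variation is $\tO(|W|/\kappa)$. Since
$|W|/\kappa\ge D^\e$, w.v.h.p.\ it equals $(X+\tO(\delta))|W|/\kappa$ up to time $\tau$.
This gives (\ref{eq:W}) up to time $\tau$.

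\subsection{Operator norms}

\begin{claim}\label{cl:spec}
W.v.h.p.\ (\ref{eq:spec}) holds for all $x\le\tau$.
\end{claim}
\begin{proof}
By interpolation in $X$ it suffices to take $X\in\{0,\dots,r-2\}$. Let
$R=A^X-\lambda(X)JFS$. This matrix is symmetric, $\|R\|_\infty=\tO(1)$, and initially
$\|R\|_2=\tO(D^{-\e})$ by (H2). Accepting $g$ replaces $R$ by $(1-Q_g)R(1-Q_g)+Y_g$.

We check that Lemma~\ref{lem:trace} applies. By Claim~\ref{cl:step}(i) and the bound on the
entries of $F$, every row of $RQ_g$ other than row $g$ has absolute sum $\tO(\theta)$. Every
column has absolute sum $\tO(1)$. Row $g$ has entries $\tO(\theta)$ and absolute sum
$\tO(1)$. The Schur test gives $\|RQ_g\|_2=\tO(\theta^{1/2})\le\delta$. Also
$\|Y_g\|_2=\tO(\theta)\le\delta$. Moreover, (\ref{eq:rates}) and Claim~\ref{cl:step} give
\[ \Big\|a\sum_gQ_g-\lambda J\Big\|_2=\tO(\delta),\qquad
\Big\|\dot R+a\sum_gY_g-\lambda R\Big\|_2=\tO(\delta),\qquad
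\Big\|a\sum_gY_g^2\Big\|_2=\tO(\theta), \]
where $\lambda=\lambda(x)$.

Fix $m$ and let $\Phi=\tr R^{2m}+N\delta^m$. By Lemma~\ref{lem:trace}, the drift of $\Phi$ is
\[ 2m\tr\Big[R^{2m-1}\Big(\dot R+a\sum_gY_g\Big)\Big]-2m\tr\Big[R^{2m}a\sum_gQ_g\Big]
+\tO(\delta^{1/2})\Phi . \]
The two main terms are $\pm2m\lambda\tr R^{2m}$, and they cancel. Since
$\tr|R|^{2m-1}\le\delta^{-1/2}\Phi$, what remains is $\tO(\delta^{1/2})\Phi$. Thus
$e^{-x/x_1}\Phi$ is a supermartingale, with initial value at most $2N\delta^m$. The
probability that $\|R\|_2$ ever exceeds $\delta^{1/4}$ is therefore at most
$2eN\delta^{m/2}$. As $m$ is arbitrary, the first bound follows.

Next take $R=F^{1/2}(S-1)F^{1/2}$, which starts at 0. The norm of $F^{1/2}SF^{1/2}$ is the
spectral radius of $FS$, which is at most 20. The jumps of $R$ are
$Y_g'=-\kappa aF^{1/2}Q_gF^{1/2}$, and
\[ \|Y'_g\|_2=\kappa a\|Q_gFQ_g\|_2\le a|\cc_g|D^{-\e}=\tO(D^{-\e}). \]
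By (\ref{eq:rates}), $\|\dot R+a\sum_gY'_g\|_2=\tO(\delta)$ and
$\|a\sum_gY_g'\|_2=\tO(1)$. All the $Y'_g$ are negative semidefinite, so
$\|a\sum_gY_g'^2\|_2=\tO(D^{-\e})$. The same calculation now applies with $Q=0$.
\end{proof}

\subsection{The stopping time}

\begin{proof}[Proof of Theorem~\ref{thm:traj}]
Assume the conclusions of the last three subsections. It suffices to show that
$\|z(x)\|_\infty<\delta$ for all $x\le\tau$. Setting $X=x$ in (\ref{eq:Z}) gives
\[ z(x)=y(x)-J_x\int_0^xA_s^sz(s)\,ds, \]
where $y(x)$ consists of an error with entries $\tO(\theta^{1/2})$ and the term
\[ -J_x\int_0^x\Big(A_s^x-A_s^s+(x-s)\partial_XA_s^X\big|_{X=x}\Big)z(s)\,ds . \]
For $X\ge s$ the matrix $\partial_XA^X_s$ is symmetric and nonnegative. Its row sums are at
most $\lambda'(X)+\tO(\delta)\le C(1+X)^{r-3}$. Hence
\[ \|y(x)\|_p\le N^{1/p}\tO(\theta^{1/2})+C(1+x)^{r-3}\int_0^x(x-s)\|z(s)\|_p\,ds . \]

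Let $\eta=\alpha/50$ and $\chi(x)=\exp(\eta\Lambda(x)+Kx)$, with $K$ a large constant. Put
$\mu=\sup_{x\le\tau}\|z(x)\|_p/\chi(x)$. Since $\Lambda(x)-\Lambda(s)\ge x^{r-2}(x-s)$, we
have
\[ \|y(x)\|_p\le\big(N^{1/p}\tO(\theta^{1/2})+\gamma\mu\big)\chi(x),\qquad
\gamma=\sup_{x\ge0}\frac{C(1+x)^{r-3}}{(\eta x^{r-2}+K)^2}. \]
Also $\int_0^x\lambda\chi\le\chi(x)/\eta$. Lemma~\ref{lem:stable}, applied with $A_s=A_s^s$,
gives
\[ \mu\le(1+C/\eta)\big(N^{1/p}\tO(\theta^{1/2})+\gamma\mu\big)+o(\mu). \]
As $\gamma\to0$ when $K\to\infty$, we may choose $K$ so that $(1+C/\eta)\gamma\le1/2$. Then
$\mu=N^{1/p}\tO(\theta^{1/2})$. Finally $\chi(x_0)\le D^{\eta+o(1)}$, because
$x_0=O(\sqrt\ell)$. Thus $\|z(x)\|_\infty\le\theta^{1/2-1/25-o(1)}<\delta$.
\end{proof}

\section{The Final Phase}\label{sec:final}

From now on $I$, $O$, $a$, $J$, $S$, $A^X$ and $w_u$ refer to time $x_0$, and we assume the
conclusions of Theorem~\ref{thm:traj}. An edge $h$ is {\bf live} if $h\subseteq O\cup I$.
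Only live edges affect the rest of the algorithm, and each has at least two open vertices.
By (C1), every vertex is in at most $\theta^{-r}$ live edges. For open $v$, let $d_j(v)$ be
the number of live edges through $v$ with exactly $j$ other open vertices. Then
$Z_v^X=\sum_jjd_j(v)a^j(X-x_0)^{j-1}$. Comparing coefficients in (\ref{eq:rows}) gives
\begin{equation}\label{eq:deg}
d_j(v)a^j=\binom{r-1}jx_0^{r-1-j}+\tO(\delta)\qquad(1\le j\le r-1).
\end{equation}

\subsection{The tree}

For $v\in O$ we unfold the live edges into a tree whose nodes are labelled by vertices. The
root has label $v$. A node with an open label $u$ has one {\bf branch} for each live edge
$h\ni u$, other than the edge through which the node was reached. This branch has $r-1$
children, labelled by the vertices of $h\sm\{u\}$. Nodes with labels in $I$ have no
branches. For a branch $e$, let $e^\circ$ be the set of its children with open labels.

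Give the nodes with open labels independent uniform priorities $t_u\in[\theta,1+\theta]$,
and let $t_e=\max_{u\in e^\circ}t_u$. A branch $e$ at a node $u$ is {\bf early} if
$t_e<t_u$. Recursively, a branch is {\bf full} if all nodes of $e^\circ$ are accepted, and a
node is accepted if none of its early branches is full. The recursion is almost surely
finite, since degrees are bounded and $j$ given priorities decrease with probability $1/j!$.

Let $\phi_v(t)$ be the probability that the root has no full branch $e$ with $t_e<t$. Let
$\phi_{u,h}(t)$ be the same probability for a node labelled $u$ and reached through $h$. Put
$\pi_{u,h}(t)=\int_\theta^t\phi_{u,h}$. Distinct subtrees are independent, so
\begin{equation}\label{eq:tree}
\phi_v(t)=\prod_{\text{live }h\ni v}\Big(1-\prod_{u\in(h\cap O)\sm\{v\}}\pi_{u,h}(t)\Big),
\end{equation}
and $\phi_{v,h}$ is the same product without the factor for $h$.

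\begin{claim}\label{cl:tree}
For $x_0\le x\le x_1$ we have $\phi_v(t(x))=(1+O(\theta^{1/4}))\,a/a(x)$ and
$\pi_{u,h}(t(x))=\tO(\theta)$. In particular, the root is accepted with probability
$(1+O(\theta^{1/4}))\,a(x_1-x_0)$.
\end{claim}
\begin{proof}
For open $v$ define $\xi_v(x)$ by $\phi_v(t(x))=e^{-\xi_v(x)}a/a(x)$, and set $\xi_v=0$ for
other $v$. Let $\zeta(x)=\int_{x_0}^x\xi$. Consider an initial interval on which
$\|\xi\|_\infty\le\theta^{1/4}$ and all the $\pi_{u,h}$ are at most $1/2$. There
$\phi_{u,h}\le2\phi_u$. As $dt=a(x)dx$, it follows that $\pi_{u,h}=\tO(\theta)$. Hence
$\phi_{u,h}=(1+\tO(\theta))\phi_u$, and
\[ \pi_{u,h}(t(x))=a\big(x-x_0-\zeta_u(x)+\tO(\theta^{1/2})\big). \]
Take logarithms in (\ref{eq:tree}) and expand to first order in $\zeta$. By (\ref{eq:deg}),
\[ -\log\phi_v=\sum_jd_j(v)a^j(x-x_0)^j-(A^x\zeta)_v+\tO(\theta^{1/2})
=\Lambda(x)-\Lambda(x_0)-(A^x\zeta)_v+\tO(\delta). \]
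That is, $\xi(x)=-A^x\zeta(x)+\tO(\delta)$ entrywise. Integrate this equation and apply
Lemma~\ref{lem:stable} to $\zeta$, with $A_s=A^s$, $J_s=J$ and $S_s=S$. Its hypotheses hold
by (\ref{eq:spec}), (C1) and (C4). We get $\|\zeta\|_p=N^{1/p}\tO(\delta)$, and so
$\|\xi\|_\infty=N^{1/p}\tO(\delta)=o(\theta^{1/4})$. By continuity the interval extends to
$x_1$. The root is accepted with probability $\int_\theta^{1+\theta}\phi_v(t)\,dt$, which
gives the last assertion.
\end{proof}

\noindent
Recall that $a(x)\sim t(x)\lambda(x)$ on $[x_0,x_1]$. The claim therefore implies that
\begin{equation}\label{eq:decay}
\text{the product (\ref{eq:tree}), with up to two factors omitted, is at most }C\theta/t .
\end{equation}

\subsection{The search}

To {\bf test} a branch $e$, first read the priorities of the open children of all branches
at nodes of $e^\circ$. These branches and all their children are then {\bf seen}. Next test
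the early ones in increasing order of $t_{e'}$, with a fixed rule for ties. As soon as one
is found to be full, stop and report that $e$ is not full. If none is full, report that $e$
is full. The {\bf search from $v$} sees the root, reads its priority, and runs this
procedure with the root in place of $e^\circ$. It decides whether the root is accepted.

Give a live edge $h$ with $d+1$ open vertices the weight $\omega(h)=(\theta\ell)^d/\ell$.
By (\ref{eq:times}) we have $\theta\ell\le Cx_0a$ and $x_1^{r-1}\le\ell$. So (\ref{eq:deg})
gives
\begin{equation}\label{eq:omega}
\theta^{r-1}\le\omega(h)\le1,\qquad\sum_{\text{live }h\ni v}\omega(h)\le C\quad(v\in O).
\end{equation}
A {\bf fork} is a nonempty set $\cf$ of branches that is the union of at most two paths
descending from the root. Its weight is
$\omega(\cf)=K^{-|\cf|}\prod_{e\in\cf}\omega(e)$, where $\omega(e)$ is the weight of the
underlying edge. Here $K$ is a new constant, large in terms of $r$ and $\e$. Below, a
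constant $C$ may depend on $K$ only when it is an exponent of $\theta$.

\begin{claim}\label{cl:seen}
The search sees all branches of a given fork $\cf$ with probability at most
$\theta^{-C}\omega(\cf)$.
\end{claim}
\begin{proof}
Consider first a descending path $e_1,\dots,e_j$, and the event that a test of $e_1$ would
lead to a test of $e_j$. Put $s_i=t_{e_i}$. The event requires $s_1>\dots>s_j$. For each
$i<j$ it also requires that no node $u\in e_i^\circ$ has a full branch $e'\neq e_{i+1}$ with
$t_{e'}<\min(t_u,s_{i+1})$. Given the priorities in $e_1^\circ,\dots,e_j^\circ$, these
requirements concern disjoint subtrees. By (\ref{eq:decay}), their joint probability is at
most
\[ \prod_{i<j}\ \prod_{u\in e_i^\circ}\frac{C\theta}{\min(t_u,s_{i+1})} . \]
Let $d=|e_i^\circ|\le r-1$, and integrate over the priorities in $e_i^\circ$ with maximum
$s_i$. The result is at most
\[ d\,\frac{C\theta}{s_{i+1}}
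\Big(C\theta\Big(\log\frac{s_{i+1}}\theta+\frac{s_i}{s_{i+1}}\Big)\Big)^{d-1}ds_i
\le C\omega(e_i)\Big(\frac{s_i}{s_{i+1}}\Big)^{r-1}\frac{ds_i}{s_i}. \]
This bound also holds for $i=j$ if we set $s_{j+1}=\theta$. The ratios telescope, so the
event has probability at most
\[ \Big(\frac2\theta\Big)^{r-1}\frac{(C\log(2/\theta))^j}{j!}\prod_i\omega(e_i)
\le\theta^{-C}K^{-j}\prod_i\omega(e_i), \]
where we used $y^j/j!\le K^{-j}e^{Ky}$.

If $\cf$ is seen, then all its branches other than its one or two leaves are tested. These
branches form at most three descending paths, namely a common trunk and two limbs. The
events just considered for the three paths depend on disjoint sets of priorities, so we may
multiply the bounds. By (\ref{eq:omega}), including the weights of the leaves costs a
further factor $\theta^{-C}$.
\end{proof}

For every $u\in O\cup I$ we have
\begin{equation}\label{eq:load}
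\sum_{\cf}e^{|\cf|}\omega(\cf)\le\theta^{-C},
\end{equation}
where the sum is over all forks, with any root, that have a node labelled $u$. To see this,
build the fork outwards from that node. There are at most $C^j$ shapes with $j$ branches,
including the positions of the root and of $u$. The first edge has at most $\theta^{-r}$
choices. Each later edge is attached at an open vertex, and so contributes at most $C$ by
(\ref{eq:omega}). The sum over $j$ converges when $K$ is large.

Combining (\ref{eq:load}) with Claim~\ref{cl:seen}, we find that
\begin{itemize}
\item[(S1)] each search sees at most $\theta^{-C}$ nodes in expectation;
\item[(S2)] for each $u$, the sum over $v\in O$ of the probability that the search from $v$
sees the label $u$ is at most $\theta^{-C}$;
\item[(S3)] a search sees a fork with more than $\ell$ branches with probability at most
$\theta^{-C}/D$.
\end{itemize}

\subsection{Repeated labels}

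A search has a {\bf clash} if it sees two nodes with the same label. The next claim concerns
the randomness of the first phase. Its upper tail argument, by disjoint families, is in the
spirit of \cite{jr}.

\begin{claim}\label{cl:clash}
W.v.h.p.\ the state at time $x_0$ is such that the search from a uniformly random
$v\in W\cap O$ has a clash with probability at most $\theta^{-C}D^{-\e}$.
\end{claim}
\begin{proof}
A search with a clash sees a minimal fork that has a repeated label. By (S3) we need only
consider such forks with at most $\ell$ branches, and we call them {\bf bad}. List the edges
of a bad fork as $h_1,\dots,h_j$, with parents before children. By minimality, each of
$h_1,\dots,h_{j-1}$ brings $r-1$ new vertices, while $h_j$ contains at least two old
vertices. Also $h_j$ differs from all earlier edges. Otherwise the earlier copy would
contain the node at which $h_j$ is attached, and would be either the same branch or the
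branch through which that node was reached.

Let $\Sigma$ be the sum of $a\,\omega(\cf)$ over the bad forks rooted in $W\cap O$. Write
$V(\cf)$ for the set of labels of $\cf$. Since $a\le w_u$ and $\theta\ell\le Cw_u$ for open
$u$, we have
\[ a\,\omega(\cf)\le(K\ell)^{-j}\prod_{u\in V(\cf)}Cw_u . \]
Let $\mu$ be the sum of $(K\ell)^{-j}(Cx_1/\kappa)^{|V(\cf)|}$ over all configurations in
$\ch$ of the form just described that are rooted in $W$, whether or not they are live. Let
$L=\lfloor\ell^2\rfloor$, and let $\Sigma_L$ be the part of the expansion of $\Sigma^L$ in
which the sets $V(\cf)$ are pairwise disjoint. Claim~\ref{cl:product} gives
$\E[\Sigma_L{\bf 1}[\tau=x_0]]\le\mu^L$.

We show that $\mu=\tO(D^{-\e}|W|/\kappa)$. The root contributes $\tO(|W|/\kappa)$, and there
are at most $C^j$ shapes. Each of $h_1,\dots,h_{j-1}$ contributes at most
$D(Cx_1/\kappa)^{r-1}/(K\ell)\le C/K$. If $h_j$ has a new vertex, it contributes
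$\tO(D^{-\e})$ by Lemma~\ref{lem:count}(a). Otherwise, let $h_i$ be the last edge to bring a
vertex of $h_j$, and choose $h_j$ together with $h_i$. This pair contributes $\tO(D^{-\e})$
by Lemma~\ref{lem:count}(b), with $U$ the set of vertices present before $h_i$. Summing over
$i$ and $j$ gives the bound on $\mu$.

By (\ref{eq:load}), the forks that meet the labels of $L$ given bad forks contribute at most
$\theta^{-C}$ to $\Sigma$. So if $\Sigma\ge2\theta^{-C}$ then $\Sigma_L\ge(\Sigma/2)^L$.
Markov's inequality shows that w.v.h.p.
\[ \Sigma\le2e\mu+2\theta^{-C}\le\theta^{-C}D^{-\e}|W|/\kappa . \]
As $a|W\cap O|\sim|W|/\kappa$, the result follows from Claim~\ref{cl:seen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha$ so small that $\theta^{-2}$, and the factors $\theta^{-C}$ in (S1), (S2) and
Claim~\ref{cl:clash}, are at most $D^{\e/100}$. Fix a state at time $x_0$ that satisfies
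Theorem~\ref{thm:traj} and Claim~\ref{cl:clash}. Let $\Xi$ be the proportion of $W\cap O$
that the algorithm goes on to accept. Let $\bar\pi$ be the average over $v\in W\cap O$ of
the probability that the root of the tree at $v$ is accepted.

Suppose that we run a search with each node given the true priority of its label. Then the
search reports correctly whether the algorithm accepts $v$. This follows by induction on
priority. The only edge omitted at a node is the one through which it was reached. When that
branch is early, the edge contains a vertex of larger priority, so it cannot cause a
rejection.

Choose $L=\lfloor D^{\e/8}\rfloor$ independent uniform roots in $W\cap O$, and run their
searches in turn with the true priorities. Abort a search when it is about to see more than
$D^{\e/4}$ nodes, or a label already seen by it or by an earlier search. Until it is
aborted, a search reads only fresh priorities. Given the earlier searches, it is therefore
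distributed as the search with independent priorities, aborted by the same rule. We have
$|W\cap O|\ge D^\e$. So by (S1), (S2) and Claim~\ref{cl:clash}, the conditional probability
of aborting is at most
\[ \theta^{-C}\big(D^{-\e/4}+LD^{\e/4}D^{-\e}+D^{-\e}\big)\le D^{-\e/5}\le\theta^2 . \]
If all $L$ roots are accepted, then every search reports acceptance or is aborted. The same
holds for rejection. Hence
\[ \E\,\Xi^L\le(\bar\pi+\theta^2)^L,\qquad\E(1-\Xi)^L\le(1-\bar\pi+\theta^2)^L . \]
By Markov's inequality, $|\Xi-\bar\pi|\le2\theta^2$ except with probability
$2\exp(-L\theta^2/2)$.

Now use Claim~\ref{cl:tree}, (\ref{eq:W}) and $a\ge\theta$. W.v.h.p.\ the final number of
accepted vertices in $W$ is
\[ |W\cap I|+\Xi\,|W\cap O|=\big(1+O(\theta^{1/4})\big)\big(x_0+(x_1-x_0)\big)|W|/\kappa . \]
Since $x_1=\kappa p_*+O(\theta)$, the theorem holds with $c=\alpha/5$.
\end{proof}

\section{The $H$-free Process}\label{sec:H}

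\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $V=\binom{[n]}k$, and let the edges of $\ch$ be the edge sets of the copies of $H$. Then
\[ D=\frac{r\,k!\,(n-k)!}{\aut(H)\,(n-v_H)!},\qquad\kappa=\Theta\big(n^{(v_H-k)/(r-1)}\big). \]
We verify the hypotheses of Theorem~\ref{thm:main} for some small $\e=\e(H)$.

Condition (H1) is checked as in \cite{bb}. Suppose that $j$ edges of a copy of $H$ span $v'$
vertices, where $2\le j\le r-1$. They lie in $O(n^{v_H-v'})$ copies, and strict balance
gives $v_H-v'<(v_H-k)(r-j)/(r-1)$. This bounds $\Delta_j$. As the minimum degree is at least
two, any $r-1$ edges of a copy of $H$ span all its vertices. If they form a copy with each
of two distinct $k$-sets, then these vertices include both $k$-sets. Hence
$\Gamma=O(n^{v_H-k-1})$.

For (H2), let $\beta_i$ be the proportion of ordered pairs of distinct edges of $H$ that
share exactly $i$ vertices, for $0\le i<k$. By symmetry $T=\sum_i\beta_iT_i$, where $T_i$
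moves from a $k$-set to a uniformly random $k$-set that meets it in exactly $i$ vertices.
Let $F_i$ instead keep a uniformly random $i$-subset, and extend it to a uniformly random
$k$-set. Put $F=\sum_i\beta_iF_i$. The matrices $F_i$ are symmetric and stochastic. They are
positive semidefinite, being positive multiples of the Gram matrices of the inclusion
relation between $i$-sets and $k$-sets. Also $\|T_i-F_i\|_\infty=O(1/n)$, so
$\|T-F\|_2=O(1/n)$. The entries of $F_i$ are $O(n^{i-k})$. If $\beta_i>0$, strict balance
applied to two edges gives
\begin{equation}\label{eq:two}
k-i>(v_H-k)/(r-1),
\end{equation}
and the required bound on the entries of $F$ follows.

It remains to bound $e^{-sF}$. The matrices whose entries depend only on the size of the
intersection form the algebra of the Johnson scheme. They have $k+1$ common eigenspaces, and
on these $F_{k-1}$ has the eigenvalues
\[ \frac{(k-i)(n-k-i+1)}{k(n-k+1)},\qquad i=0,\dots,k \]
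(see \cite{bh}). These eigenvalues have distinct limits as $n\to\infty$. So the projection
$\Pi_i$ onto each eigenspace is a polynomial in $F_{k-1}$ with bounded coefficients, and
$\|\Pi_i\|_\infty=O(1)$. As $F$ is positive semidefinite, $e^{-sF}$ is a combination of the
$\Pi_i$ with coefficients in $[0,1]$. This proves (H2).

Let $W$ be the family of $k$-sets containing a given vertex of $[n]$. Some two edges of $H$
intersect, so (\ref{eq:two}) holds for some $i\ge1$. Hence
$|W|=\binom{n-1}{k-1}\ge\kappa D^\e$. Apply Theorem~\ref{thm:main} and take a union bound
over the $n$ vertices.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:graph} and~\ref{thm:triangle}]
A strictly 2-balanced graph is not a matching, even with isolated vertices added. So it
properly contains a path with two edges, and $(r-1)/(v_H-2)>1$. Deleting a vertex of degree
at most one would not decrease this ratio, so there is no such vertex. Thus
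Theorem~\ref{thm:hyper} applies with $k=2$. The formula for $M$ follows from
(\ref{eq:pstar}) and $D\sim2rn^{v_H-2}/\aut(H)$.

For the triangle, $D=n-2$ and $p_*=(1+O(1/n))s/\sqrt n$. From $e^{s^2}/(2s)\sim\sqrt n$ we
get $2s^2=\log n+\log\log n+\log2+o(1)$.
\end{proof}

\section{Matrix Inequalities}\label{sec:matrix}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Put $B=Y-QR$, so that $\|B\|_2\le2\delta$. Since $QY=YQ=0$ and the trace is cyclic, the left
side equals $\tr(R+B)^{2m}$. The words with at most one factor $B$ give the three main
terms. Every other word can be written as
\[ \tr(BR^{n_1}BR^{n_2}\cdots BR^{n_j}),\qquad j\ge2,\quad n_1+\dots+n_j=2m-j . \]
Let $\rho=\delta^{1/2}$. Let $\Pi_0$ be the spectral projection of $|R|$ for $[0,\rho]$, and
for $i\ge1$ let $\Pi_i$ be the one for $(2^{i-1}\rho,2^i\rho]$. Only $O(\ell)$ of these are
nonzero. Insert $\sum_i\Pi_i$ next to each of the $j$ powers of $R$, and consider one of the
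$\tO(1)$ resulting terms. Rotate it so that the largest index $i$ is in the last position.
Write $\Pi=\Pi_i$, $\nu=2^i\rho$ and $\sigma^2=\tr[\Pi(Q+\delta^{-2}Y^2)]$. In the
Hilbert--Schmidt norm,
\begin{align*}
\|\Pi B\|_{\rm HS}&\le\|\Pi Y\|_{\rm HS}+\|\Pi Q\|_{\rm HS}\|QR\|_2\le2\delta\sigma,\\
\|B\Pi\|_{\rm HS}&\le\|Y\Pi\|_{\rm HS}+\nu\|Q\Pi\|_{\rm HS}\le2\nu\sigma .
\end{align*}
Use these bounds for the two factors $B$ adjacent to $\Pi$, and operator norms for all other
factors. The term is at most
\[ 4\delta\nu\sigma^2(2\delta)^{j-2}\nu^{2m-j}=O(\delta/\nu)\,\nu^{2m}\sigma^2 \]
in absolute value. Finally $\delta/\nu\le\delta^{1/2}$, and
$\nu^{2m}\Pi\preceq4^m(R^{2m}+\delta^m)$ in the positive semidefinite order.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
For $s<x$ let $U(x,s)=e^{-(\Lambda(x)-\Lambda(s))F}$ and
$G(x,s)=\lambda(s)J_xU(x,s)FS_s$. The matrix $J_sU(x,s)FS_s$ is symmetric, and its
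$\ell^\infty$ norm is at most $20/\e$. Since $J_x=J_xJ_s$, it follows that
$\|G(x,s)\|_p\le C\lambda(s)$, and likewise in $\ell^\infty$. Substituting the equation for
$z$, and using $G(x,u)J_u=G(x,u)$, we obtain
\[ y(x)-\int_{x'}^xG(x,s)y(s)\,ds=z(x)+\int_{x'}^xE(x,s)z(s)\,ds, \]
where
\[ E(x,s)=J_xA_s-G(x,s)-\int_s^xG(x,u)A_s\,du . \]
It suffices to show that $\|E(x,s)\|_p$ is at most a negative power of $D$. Clearly
$\|E(x,s)\|_\infty=\tO(1)$. So by the Riesz--Thorin inequality it is enough to prove that
$\|E(x,s)\|_2=\tO(\delta^{1/4})$.

We have $\|G(x,u)\|_2\le C\lambda(u)$, by symmetry as above. Replacing $A_s$ by
$\lambda(s)J_sFS_s$ therefore changes $E(x,s)$ by $\tO(\delta^{1/4})$ in this norm. Now
$S_uJ_s=S_u$ for $u\ge s$, and $\int_s^x\lambda(u)U(x,u)F\,du=1-U(x,s)$. So after the
replacement $E(x,s)$ becomes
\[ -\lambda(s)\int_s^x\lambda(u)\,J_xF^{1/2}\,U(x,u)\,
\big[F^{1/2}(S_u-1)F^{1/2}\big]\,F^{1/2}S_s\,du . \]
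Here $\|U(x,u)\|_2\le1$, and the bracket has norm $\tO(\delta^{1/4})$. As $S_s$ is a
positive multiple of $J_s$,
\[ \|J_xF^{1/2}\|_2\,\|F^{1/2}S_s\|_2\le\|J_sF^{1/2}\|_2\,\|F^{1/2}S_s\|_2
=\|F^{1/2}S_sF^{1/2}\|_2\le20 . \qedhere \]
\end{proof}

\end{document}
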